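\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,paralist,hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{observation}{Observation}
\newtheorem{problem}{Problem}
\newenvironment{facts}{\noindent\textit{Related facts. }}{\par\medskip}
\newcommand{\dg}{^\circ}

\title{The tetrahedra that tile space face-to-face}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tetrahedron \emph{tiles face-to-face} if three-dimensional space can be filled with congruent copies of it, mirror images allowed, so that each face of a copy is also a face of another copy. Sommerville and Edmonds determined the four shapes that do so without the help of mirror images. With mirror images there are infinitely many shapes, and it has remained open whether all of them are known. In this article we complete the classification, by counting how the dihedral angles of the tiles can be distributed over the edges of a tiling. The tetrahedra that tile face-to-face are the members of Goldberg's first two families, and a half, a quarter and an eighth of Sommerville's first tetrahedron. Consequently, each of them has a tile-transitive tiling, and no acute tetrahedron tiles face-to-face.
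\end{abstract}

\section{Introduction}

\subsection{Tilings by congruent tetrahedra}

\paragraph{Face-to-face tilings}
A \emph{tiling} by a tetrahedron $T$ is a family of congruent copies of $T$ (\emph{tiles}) that cover $\mathbb{R}^3$ and have disjoint interiors. Reflected copies count as congruent. A tiling is \emph{face-to-face} if every triangular face of a tile is a face of a second tile. In that case two intersecting tiles always meet in a common vertex, edge or face, because the tiles containing a point are connected through the faces containing that point. A tiling is \emph{tile-transitive} if its symmetries act transitively on the tiles. When we list tetrahedra, we do so up to similarity.

\paragraph{Hill tetrahedra and their halves}
Take linearly independent vectors $v_1,v_2,v_3$ of equal length, such that the three angles between them are equal. The points $0$, $v_1$, $v_1+v_2$, $v_1+v_2+v_3$, which we label $1,2,3,4$, span a \emph{Hill tetrahedron}~\cite{hill}. For some $\alpha\in(\pi/6,\pi/2)$, its dihedral angles are $\alpha$ at the edges $12$ and $34$, $\pi-2\alpha$ at $23$, $\pi/2$ at $13$ and $24$, and $\pi/3$ at $14$. We denote it by $H(\alpha)$. A half-turn maps it to itself and reverses the order of the vertices, so there are two ways to cut it into congruent halves. The plane through $23$ and the midpoint of $14$ produces a tetrahedron $H'(\alpha)$. The plane through $14$ and the midpoint of $23$ produces a tetrahedron $H''(\alpha)$. These are the three families of Goldberg~\cite{goldberg}.

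\paragraph{Sommerville tetrahedra}
In the customary numbering, Sommerville's~\cite{sommerville} tetrahedra No.~1 and No.~3 are $H(\pi/3)$ and $H'(\pi/4)$. His No.~2, which we call $S_2$, results from cutting $H(\pi/3)$ along a mirror plane. His No.~4, which we call $S_4$, is spanned by a face and the centre of $H(\pi/3)$. Cutting $S_4$ along its mirror plane gives $H''(\pi/4)$; see Table~\ref{tab:coordinates}.

\begin{table}[b]
\centering
\begin{tabular}{llc}
tetrahedron & vertices & relative volume\\
\hline
$H(\pi/3)$ & $(\pm2,0,-1)$, $(0,\pm2,1)$ & $1$\\
$S_2$ & $(0,0,-1)$, $(2,0,-1)$, $(0,\pm2,1)$ & $1/2$\\
$S_4$ & $(0,0,0)$, $(\pm2,0,-1)$, $(0,2,1)$ & $1/4$\\
$H''(\pi/4)$ & $(0,0,0)$, $(0,0,-1)$, $(2,0,-1)$, $(0,2,1)$ & $1/8$
\end{tabular}
\caption{Sommerville's first tetrahedron and three of its parts.}
\label{tab:coordinates}
\end{table}

\subsection{Classifying the tiles: our results}

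\paragraph{Problem statement}
The question which tetrahedra fill space goes back to Aristotle; Senechal~\cite{senechal} tells its history. Sommerville studied face-to-face tilings without mirror images and found the four shapes above. Edmonds~\cite{edmonds} closed a gap in the proof that there are no others. We consider the same problem with mirror images allowed. In other words, which tetrahedra can be the only element shape of a conforming mesh of space?

\paragraph{What was known?}
The closest earlier work is that of Bongiovanni et al.~\cite{bongiovanni}. They sort tetrahedra into 25 types according to which edges have equal length, and identify the face-to-face tiles of fifteen types. For the other ten types they show, by a computer search, that no tile has smaller surface area for its volume than $H(\pi/3)$. They conjecture that the tiles in the literature are all there are. Chentouf and Sun~\cite{chentouf} study tetrahedra whose dihedral angles are rational multiples of $\pi$, starting from the list of Kedlaya et al.~\cite{kedlaya}, and reduce the candidates to Hill tetrahedra and 40 sporadic shapes. Delgado Friedrichs and Huson~\cite{delgado} classify tetrahedral tilings topologically, under the assumption of tile-transitivity.

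\paragraph{Which tetrahedra tile face-to-face?}
We obtain the full answer, with no assumptions on angles or symmetry. It confirms the conjecture of Bongiovanni et al.\ for face-to-face tilings.

\begin{theorem}\label{main1}
A tetrahedron tiles $\mathbb{R}^3$ face-to-face if and only if it is similar to $H(\alpha)$ or $H'(\alpha)$ for some $\alpha\in(\pi/6,\pi/2)$, or to one of $S_2$, $S_4$ and $H''(\pi/4)$.
\end{theorem}

The ``if'' part is known; our contribution is the converse. We do not classify the tetrahedra whose tilings all fail to be face-to-face.

\paragraph{Can a tile force asymmetry, or be acute?}
The second part of Hilbert's eighteenth problem asks for tiles that have no tile-transitive tiling. Theorem~\ref{main1} shows that there are none in our setting.

\begin{theorem}\label{main2}
Every tetrahedron that tiles face-to-face has a tile-transitive face-to-face tiling.
\end{theorem}

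A simplex is \emph{acute} if all its dihedral angles are less than $\pi/2$. Eppstein et al.~\cite{eppstein} triangulated space with acute tetrahedra of several shapes, and considered it likely that one shape cannot suffice. This is indeed so.

\begin{theorem}\label{main3}
No acute tetrahedron tiles $\mathbb{R}^3$ face-to-face.
\end{theorem}

This follows from Theorem~\ref{main1} by inspection. The three dihedral angles of $S_4$ at the centre of $H(\pi/3)$ add up to $2\pi$, and every other shape on the list has a right dihedral angle.

\paragraph{Where does the method come from?}
We adapt the angle counting that Gottschau, Haverkort and Matzke~\cite[Sections 4 and 5]{gottschau} apply to reptilings of triangles. Their idea is that every angle of the tile is supplied equally often. A shortage of a large angle at one vertex must therefore be made up elsewhere, and usually there is no room to do so. They sharpen the count by a parity condition, found by walking around a vertex. We do both with dihedral angles around edges.

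Two ingredients have been used for tetrahedra before. Walks around an edge are encoded in the edge-length graphs of~\cite{bongiovanni}, and averaging over large balls underlies the linear programs that~\cite{chentouf} solves for individual shapes. To let even a single shortage count in an infinite tiling, we first make all local configurations occur with positive density, as Rao~\cite{rao} does for pentagons. The count then disposes of entire continuous families of shapes. No computer search is involved; the decimals below are values of explicit expressions.

\paragraph{Contents of this article}
Section~\ref{sec:prelim} sets up the counting lemma. Section~\ref{sec:known} constructs the tilings and treats tilings generated by reflections. We then deal with tetrahedra that have three equal edges at a vertex (Section~\ref{sec:hub}), an equilateral face (Section~\ref{sec:equilateral}), a half-turn symmetry (Section~\ref{sec:halfturn}), or no symmetry (Section~\ref{sec:asymmetric}). The last of these sections completes the proof of Theorem~\ref{main1}. Open problems follow in Section~\ref{sec:further}.

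\section{Preliminaries}\label{sec:prelim}

From here until Section~\ref{sec:further}, all tilings are face-to-face. The vertices of $T$ are $1,2,3,4$. The edge $ij$ has length $\ell_{ij}$ and dihedral angle $\theta_{ij}$. A small sphere around vertex $i$ meets $T$ in a spherical triangle, whose angles are dihedral angles and whose sides are face angles. Thus, for $\{i,j,k,l\}=\{1,2,3,4\}$,
\begin{gather}
\theta_{ij}+\theta_{ik}+\theta_{il}>\pi,\label{eq:vertex}\\
\cos\theta_{il}=-\cos\theta_{ij}\cos\theta_{ik}+\sin\theta_{ij}\sin\theta_{ik}\cos\angle jik.\label{eq:cos}
\end{gather}
A vertex whose three edges have equal length is a \emph{hub}.

\begin{observation}\label{obs:legs}
If $\ell_{12}=\ell_{13}$, then $\theta_{12}-\theta_{13}$ and $\ell_{34}-\ell_{24}$ have the same sign or are both zero.
\end{observation}
\begin{proof}
Project vertex $4$ onto the plane $123$. The signed distances from its image to the lines $12$ and $13$ are proportional to $\cot\theta_{12}$ and $\cot\theta_{13}$. So both differences record on which side of the axis of the isosceles triangle $123$ the image lies.
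\end{proof}

Two tiles with a common face $F$ form a \emph{joint}. The joint is \emph{plain} if the tiles are mirror images in the plane of $F$, and \emph{twisted} otherwise.

\begin{lemma}\label{lem:joints}
Any two congruent faces of $T$ are exchanged by a symmetry of $T$. Suppose a twisted joint has a face $F$ that is not equilateral. Then $F$ is isosceles, the tiles are exchanged by the half-turn about the axis of $F$, and their fourth vertices are not equidistant from the ends of the base of $F$.
\end{lemma}
\begin{proof}
If $123$ and $124$ are congruent, then $\{\ell_{13},\ell_{23}\}=\{\ell_{14},\ell_{24}\}$. Hence one of the permutations $(34)$ and $(12)(34)$ preserves all edge lengths. It follows that in any joint, some isometry maps one tile to the other and $F$ to itself. If it fixes the vertices of $F$, the joint is plain. Otherwise $F$ is isosceles and the isometry is the half-turn. If the fourth vertex is equidistant from the ends of the base, the half-turn and the reflection give it the same image, and the joint is plain again.
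\end{proof}

The \emph{ring} of an edge of a tiling consists of the tiles that contain it. A tiling is \emph{recurrent} if there is a radius such that each of its rings has a congruent copy, within the tiling, in every ball of that radius.

\begin{lemma}\label{lem:recurrent}
If $T$ has a tiling, then it has a recurrent tiling.
\end{lemma}
\begin{proof}
A tile can be attached to a given face in only finitely many ways. So there are finitely many rings up to congruence, and finitely many ways to tile up to a given distance from a given tile. Choose a tiling with as few types of rings as possible. Suppose one of these types is absent from arbitrarily large balls. Move a tile at the centre of each such ball to a fixed position. K\"onig's lemma then yields a tiling with fewer types of rings, a contradiction.
\end{proof}

Whenever we derive restrictions on $T$, we work in a recurrent tiling. The following lemma plays the part that Euler's formula plays in~\cite{gottschau}.

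\begin{lemma}\label{lem:balance}
\textbf{(Balance lemma)} Give the six edges of $T$ real weights that add up to zero and are invariant under the symmetries of $T$. Let the \emph{load} of an edge of a recurrent tiling be the sum of the weights that it receives from the tiles in its ring. Then either all loads are zero, or both positive and negative loads occur.
\end{lemma}
\begin{proof}
Add up the loads of the edges in a ball of radius $\rho$. Tiles inside the ball contribute zero and only $O(\rho^2)$ tiles cross its boundary, so the sum is $O(\rho^2)$. If one load were positive and none negative, recurrence would make the sum at least a positive constant times $\rho^3$. The case of opposite signs is the same.
\end{proof}

Edges whose weight we do not mention get weight zero. The dihedral angles in a ring add up to $2\pi$. We call this equation, or half of it, the \emph{relation} of the ring. The word will only refer to rings that occur in the tiling at hand.

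\section{The known tilings}\label{sec:known}

\subsection{Constructions}\label{sec:constructions}

We recall a tile-transitive tiling for each shape in Theorem~\ref{main1}. This proves the ``if'' part, and reduces Theorem~\ref{main2} to Theorem~\ref{main1}.

Use coordinates $x_1,x_2,x_3$ with respect to the basis $v_1,v_2,v_3$. The planes $x_i\in\mathbb{Z}$ and $x_i-x_j\in\mathbb{Z}$ cut space into tetrahedra, one of which is $H(\alpha)$. Integer translations and coordinate permutations are isometries, and together they act transitively on the tiles. The half-turn $(x_1,x_2,x_3)\mapsto(1-x_3,1-x_2,1-x_1)$ of $H(\alpha)$ also preserves the tiling. Subdividing every edge in the direction $v_1+v_2+v_3$ at its midpoint therefore gives a tile-transitive tiling by $H'(\alpha)$.

By Coxeter's classification~\cite{coxeter}, exactly three tetrahedra have all dihedral angles of the form $\pi/p$ with $p\in\mathbb{N}$, namely $H(\pi/3)$, $H(\pi/4)$ and $S_2$. Each generates a tile-transitive tiling by reflections in its faces. In the tiling by $H(\pi/3)$, all eight symmetries of a tile preserve the tiling. Joining each tile's faces to its centre gives a tile-transitive tiling by $S_4$. Subdividing, in addition, the long edges at their midpoints gives one by $H''(\pi/4)$.

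\subsection{Tilings with only plain joints}

The next lemma is essentially known; compare~\cite[Section 5]{bongiovanni}.

\begin{lemma}\label{lem:plain}
If $T$ has no equilateral face and has a tiling in which all joints are plain, then $T$ is $H(\pi/3)$, $H(\pi/4)$, $S_2$ or $H'(\pi/4)$.
\end{lemma}
\begin{proof}
Such a tiling is determined by any one tile, so the reflection in any face preserves it. These reflections generate a discrete group. Its mirrors cut space into chambers with dihedral angles of the form $\pi/p$. A mirror that meets the interior of $T$ is a mirror plane of $T$, and corresponds to a transposition of two vertices. Two such transpositions must be disjoint, as no face is equilateral. Hence the chambers are tetrahedra, and $T$ results from $H(\pi/3)$, $H(\pi/4)$ or $S_2$ by at most two doublings, each across a face with two right dihedral angles.

Doubling $H(\pi/4)$ in this way gives $S_2$. Doubling $S_2$ gives $H(\pi/3)$ or $H'(\pi/4)$. These last two have no face with two right dihedral angles.
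\end{proof}

\begin{observation}\label{obs:mirror}
If $T$ has a mirror plane, but no hub and no equilateral face, then all joints are plain.
\end{observation}
\begin{proof}
Say $\ell_{13}=\ell_{14}$ and $\ell_{23}=\ell_{24}$. Neither length equals $\ell_{12}$, so $123$ and $124$ can be isosceles only with base $12$. For each isosceles face, the fourth vertex is then equidistant from the ends of the base. Now apply Lemma~\ref{lem:joints}.
\end{proof}

\section{Tetrahedra with a hub}\label{sec:hub}

Let vertex $1$ be a hub with edges of length one. We call $234$ the \emph{floor} and the other faces \emph{walls}. The hub lies at height $h=\sqrt{1-R^2}$ above the circumcentre $O$ of the floor, where $R<1$ is the circumradius. For an edge $e$ of the floor, let $A_e$ be the opposite angle of the floor.

Consider the wall over $e$, and the plane through $O$ and either leg of this wall. Let $\varphi_e\in(-\pi/2,\pi/2)$ be the angle between them, with the sign of $\cos A_e$. Then \emph{the dihedral angle between the walls over $e$ and $f$ is $\varphi_e+\varphi_f$}. Moreover,
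\begin{equation}\label{eq:hub}
h\cot\theta_e=R\cos A_e,\qquad \cos\varphi_e=\sin A_e\sin\theta_e,\qquad R\sin\varphi_e=\cos\theta_e .
\end{equation}
To see this, put $O$ at the origin and the ends of $e$ at $(R\cos A_e,\pm R\sin A_e,0)$. The first equation is then immediate. The second is the inner product of the normals $(\sin\theta_e,0,\cos\theta_e)$ and $(\sin A_e,-\cos A_e,0)$. The third follows from the first two.

\begin{theorem}\label{thm:hub}
If $T$ has a tiling, a hub, and no equilateral face, then $T$ is $H'(\pi/4)$ or $S_4$.
\end{theorem}
\begin{proof}
No edge of the floor has length one, so walls meet walls and floors meet floors. Around a floor edge, walls and floors alternate. Floor edges of equal length have equal $\theta_e$ and equal $\varphi_e$, so $\theta_e=\pi/p_e$ for integers $p_e\geq2$. Tiles that share a wall share their hub. Hence each hub is the hub of all $N\geq4$ tiles that contain it. Its solid angle is $4\pi/N=2\sum\varphi_e-\pi$, that is,
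\begin{equation}\label{eq:N}
\textstyle\sum\varphi_e=\pi/2+2\pi/N.
\end{equation}

Suppose first that some $p_e$ is $2$. Then $A_e=\pi/2$ and $\varphi_e=0$, and the other two numbers, say $q$ and $r$, are at least $3$. Equation~\eqref{eq:cos} at the right-angled vertex of the floor, together with~\eqref{eq:N}, gives
\[
2\cos(\pi/q)\cdot2\cos(\pi/r)=2\cdot2\sin(2\pi/N).
\]
Let $v$ be a 2-adic valuation on the algebraic numbers, with $v(2)=1$. The right-hand side has valuation at least $1$. For a root of unity $\zeta\neq1$, the value $v(1-\zeta)$ is $2^{1-k}$ if $\zeta$ has order $2^k$, and zero otherwise. So $v(2\cos(\pi/q))=v(1+e^{2\pi i/q})$ is $2/q$ if $q$ is a power of two, and zero otherwise. This forces $q=r=4$, and $T$ is $H'(\pi/4)$.

Now let all $p_e$ be at least $3$. By~\eqref{eq:hub} we have $\varphi_e>\pi/2-\pi/p_e\geq30\dg$. The tiles at a hub triangulate a small sphere, with one arc for each wall. Give each arc the value $\varphi_e$ of its wall. The values at a vertex of the triangulation add up to $\pi$, so all degrees are $3$, $4$ or $5$. We claim that $N=4$. Suppose not; then $\sum\varphi_e<\pi$.

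If the floor is scalene, the $p_e$ are distinct, and the three values satisfy $\varphi>30\dg$, $\varphi'>45\dg$ and $\varphi''>54\dg$. Consecutive arcs at a vertex have different values. Degree $3$ would give $\sum\varphi_e=\pi$, and degree $5$ would give a sum above $2\cdot30\dg+2\cdot45\dg+54\dg$. So all degrees are $4$. By Euler's formula there are six vertices and $N=8$, so $\sum\varphi_e=135\dg$. Two of the four arcs of value $\varphi''$ must share a vertex. The other two arcs there have value $\varphi$, since $30\dg+45\dg+2\cdot54\dg>180\dg$. But then $\varphi+\varphi''=90\dg$ and $\varphi'=45\dg$, a contradiction.

If the floor is isosceles, the values are $\varphi,\varphi,\psi$ with $\varphi\neq\psi$, and the larger one exceeds $45\dg$. At a vertex we have $m\varphi+n\psi=\pi$, where $n\leq m$ because arcs of value $\psi$ are never consecutive. In total there are twice as many arcs of value $\varphi$ as of value $\psi$, and $(m,n)=(2,1)$ is excluded. So both $m<2n$ and $m>2n$ occur. The first means $(2,2)$, because $3\varphi+2\psi>\pi$. Thus $\varphi+\psi=90\dg$, with $30\dg<\varphi<60\dg$ and $\varphi\neq45\dg$. Of the options $(3,0)$, $(4,0)$, $(3,1)$, $(4,1)$, $(5,0)$ for the second, this leaves only $(5,0)$. So $\varphi=36\dg$ and $\psi=54\dg$. The value $36\dg$ requires $p_e=3$. By~\eqref{eq:hub}, the dihedral angle that belongs to $\psi$ has cosine $\sin54\dg/(2\sin36\dg)\approx0.688$. This is not of the form $\cos(\pi/p)$, which proves the claim.

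The four tiles at a hub thus form a tetrahedron $U$ with four congruent faces, and the copies of $U$ form a tiling. Opposite edges of $U$ have equal length, so a copy of $U$ is determined by one face and the side on which it lies. Hence all joints between copies of $U$ are plain. By Lemma~\ref{lem:plain}, $U$ is $H(\pi/3)$, the only shape listed there with four congruent faces. Therefore $T$ is $S_4$.
\end{proof}

\section{No tile has an equilateral face}\label{sec:equilateral}

\begin{theorem}\label{thm:equilateral}
A tetrahedron with an equilateral face has no face-to-face tiling.
\end{theorem}

Suppose $T$ has a tiling and $123$ is equilateral with side length one. Equation~\eqref{eq:cos} becomes
\begin{equation}\label{eq:equi}
\cos\theta_{i4}=-\cos\theta_{ij}\cos\theta_{ik}+\tfrac12\sin\theta_{ij}\sin\theta_{ik}\qquad(\{i,j,k\}=\{1,2,3\}).
\end{equation}
We distinguish cases by the number of unit edges at vertex $4$. There cannot be three, since $\arccos\frac13$ does not divide $2\pi$.

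\subsection{Zero or two further unit edges}

\begin{observation}\label{obs:irrational}
Suppose $\ell_{24}=\ell_{34}$ and $\theta_{14}=2\pi/n$ with $n\in\mathbb{N}$, and put $B=\theta_{12}=\theta_{13}$. Then either $B=\pi/2$, or $n\in\{3,4,5\}$ and $B/\pi$ is irrational. If $B$ is acute, it is approximately $35.26\dg$, $54.74\dg$ or $69.09\dg$.
\end{observation}
\begin{proof}
Equation~\eqref{eq:equi} gives $\sin B=\frac2{\sqrt3}\cos(\pi/n)$. So $3\leq n\leq6$, and $n=6$ gives $B=\pi/2$. For $n=3,4,5$ the number $2\cos2B$ is $\frac23$, $-\frac23$, $-\frac23\sqrt5$, respectively, which is not an algebraic integer.
\end{proof}

Write $C=\theta_{23}$. If $B/\pi$ is irrational, then at most one integer pair $(m,m')$ satisfies $mB+m'C=2\pi$.

\paragraph{Two unit edges}
Let $\ell_{24}=\ell_{34}=1\neq\ell_{14}$. Then $\theta_{14}$ divides $2\pi$, and the four edges $12,13,24,34$ have dihedral angle $B$. Equation~\eqref{eq:equi} with $i=2$ gives $\tan(C/2)=2\cot B$. So $B$ is acute, and all unit edges of the tiling have the same relation $mB+m'C=2\pi$. By the balance lemma, $m=4m'$. But $4B+C$ is approximately $282.1\dg$, $328.4\dg$ or $351.1\dg$, and so does not divide $2\pi$.

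\paragraph{No unit edges}
By Lemma~\ref{lem:joints}, the three faces at vertex $4$ have only plain joints. So $\theta_{i4}=2\pi/n_i$ for integers $n_i$. Copies of the two faces at the edge $i4$ alternate around it, so $n_i$ is even unless $\ell_{j4}=\ell_{k4}$. Around a unit edge the tiles come in mirror pairs. Its relation therefore expresses $\pi$ as a combination of $\theta_{12},\theta_{13},\theta_{23}$ with non-negative integer coefficients.

Suppose first that $\ell_{24}=\ell_{34}$, so that the relations read $mB+m'C=\pi$. If $\ell_{14}=\ell_{24}$ as well, then $B=C$ divides $\pi$ and must be $\pi/2$; but no face has three right dihedral angles. So $\ell_{14}\neq\ell_{34}$, and $n_2$ is even. By the balance lemma some relation has $m\geq2m'$, hence $m\geq2$ and $B\leq\pi/2$. If $B=\pi/2$, then $\cos\theta_{24}=\frac12\sin C$ lies strictly between $0$ and $\frac12$, which is impossible for even $n_2$. So $B$ is acute, there is only one relation, and the balance lemma makes it $m'(2B+C)=\pi$. If $m'=1$, then~\eqref{eq:equi} gives $\cos\theta_{24}=\cos^3B$, which is approximately $0.544$, $0.192$ or $0.045$. If $m'\geq2$, then $B\approx35.26\dg$ and $m'=2$, and $\cos\theta_{24}\approx-0.674$. None of these values is of the form $\cos(\pi/p)$.

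Now suppose $\ell_{14},\ell_{24},\ell_{34}$ are distinct. Then all $n_i$ are even, and $B=\theta_{12}$, $B'=\theta_{13}$ and $C$ are distinct by Observation~\ref{obs:legs}. By~\eqref{eq:vertex} we may assume $\theta_{14}=\pi/2$, which means
\[
\tan B\tan B'=2 .
\]
A second right dihedral angle at vertex $4$ would force $C\in\{B,B'\}$. So $\theta_{24}$ and $\theta_{34}$ are $\pi/3$ and $\pi/p$ in some order, with $p\in\{3,4,5\}$.

Write the relations as $xB+yB'+zC=\pi$. If $B$ and $B'$ were both obtuse, all relations would have $x+y<2z$, contrary to the balance lemma. So both are acute, and $B+B'>\pi/2$. Since $\cos\theta_{24}\geq\frac12$, Equation~\eqref{eq:equi} shows that $C$ is obtuse. Say $B>B'$, so that $B>\pi/4$. A relation with $z>0$ then reads $B+C=\pi$ or $yB'+C=\pi$. They cannot all be of the second form with $y\geq2$, since then $y-z$ would be sometimes positive and never negative. Hence $C$ is supplementary to $B$ or to $B'$.

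Drop the assumption $B>B'$ and choose the labels so that $B+C=\pi$. Then~\eqref{eq:equi} gives
\[
\cos\theta_{24}=\tfrac12(1+\cos^2B),\qquad\cos\theta_{34}=2\cos B\cos B'.
\]
So $\theta_{24}\in\{\pi/4,\pi/5\}$ and $\theta_{34}=\pi/3$. It follows that $(1+\tan^2B)(1+\tan^2B')=16$, and thus $\tan^2B=\frac12(11\pm\sqrt{105})$. This makes $\cos\theta_{24}$ approximately $0.543$ or $0.863$, a contradiction.

\subsection{One further unit edge}

Let $\ell_{14}=1$ and $\ell_{24},\ell_{34}\neq1$. Vertex $1$ is a hub, and we use the notation of Section~\ref{sec:hub}. Floors and walls still alternate around $24$ and $34$, so $\theta_{24}=\pi/q$ and $\theta_{34}=\pi/r$, say with $q\leq r$. Put $\varphi=\varphi_{24}$, $\varphi'=\varphi_{34}$, $\psi=\varphi_{23}$, $\delta=\theta_{23}$ and $A=A_{23}$. The dihedral angles at the unit edges are
\[
\theta_{12}=\varphi+\psi,\qquad\theta_{13}=\varphi'+\psi,\qquad\theta_{14}=\varphi+\varphi',\qquad\theta_{23}=\delta .
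\]
Since $2R\sin A=1$, we have $30\dg<A<150\dg$. From~\eqref{eq:hub} we obtain
\begin{equation}\label{eq:paw}
\begin{gathered}
\sin\varphi=2\sin A\cos(\pi/q),\qquad\sin\varphi'=2\sin A\cos(\pi/r),\\
\tan\psi=2\cot\delta,\qquad\sin\psi=\tfrac2{\sqrt3}\cos A,\qquad h/R=\sqrt3\cos\psi .
\end{gathered}
\end{equation}
If $q\geq3$, then $\cos A_{24}=\sqrt3\cos\psi\cot(\pi/q)\geq\cos\psi$, and likewise for $A_{34}$. Therefore
\begin{equation}\label{eq:twopsi}
\pi-A=A_{24}+A_{34}\leq2|\psi|\quad\text{if $q\geq3$, with equality if $q=r=3$.}
\end{equation}

Consider the ring of a unit edge of the tiling. Call a tile of the ring an \emph{$ij$-tile} if it has its edge $ij$ there. If the ring contains equilateral faces, these cut it into pieces of two kinds:
\begin{compactitem}
\item a \emph{couple} consists of two $23$-tiles with a common floor, and has total angle $2\delta$;
\item a \emph{chain} has a $12$- or $13$-tile at each end, and any number of $14$-tiles in between. It has $j\geq1$ inner walls, and its total angle is twice the sum of $\psi$ and $j$ terms that alternate between $\varphi$ and $\varphi'$.
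\end{compactitem}

\paragraph{Case (i): $A\geq\pi/2$}
Here $q\geq3$. With $A'=\pi-A$, Equations \eqref{eq:paw} and~\eqref{eq:twopsi} give $\sin(A'/2)\leq\frac2{\sqrt3}\cos A'$, so $A'<65\dg$. In particular $\delta$ is obtuse and $\psi<0$. Next, $\cos\varphi\leq\frac{\sqrt3}2\sin A_{24}\leq\sin(\frac{\sqrt3}2A_{24})$, and likewise for $\varphi'$. Hence
\[
\theta_{14}\geq\pi-\tfrac{\sqrt3}2A'>120\dg .
\]
With $t=\tan(\delta-\pi/2)$ we have $\tan|\psi|=2t$. So $|\psi|-(\delta-\pi/2)=\arctan\frac{t}{1+2t^2}<20\dg$, that is, $\delta+\psi>70\dg$.

Call $\theta_{14}$ and $\theta_{23}$ \emph{large}, and $\theta_{12}$ and $\theta_{13}$ \emph{small}. A ring cannot hold two couples or three $14$-tiles. Nor can it hold a couple and a $14$-tile: together with the chain of that tile, the couple would take up at least $2(\delta+\psi+\theta_{14})>2\pi$. So a ring has at most two large angles.

Two angles of a spherical triangle add up to less than $\pi$ if the two opposite sides do. The sides opposite to $\theta_{23}$ and $\theta_{12}$ at vertex $2$ are $\angle124$ and $\angle324$, which are acute. The sides opposite to $\theta_{14}$ and $\theta_{12}$ at vertex $1$ are $\angle213=\pi/3$ and $\angle314$, and the latter is below $\pi/3$ because $\ell_{34}<1$. The same holds with $2$ and $3$ exchanged. Thus a large and a small angle always add up to less than $\pi$. To reach $2\pi$, the ring of every unit edge must have more small angles than large ones. This contradicts the balance lemma.

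\medskip
In the remaining cases $A$, $\delta$ and $\psi$ lie in $(0,\pi/2)$. A ring with $z$ chains and $w$ couples has a relation
\begin{equation}\label{eq:chains}
x\varphi+y\varphi'+z\psi+w\delta=\pi,\qquad x+y\geq z .
\end{equation}
Give $12$ and $13$ weight $1$, and give $23$ weight $-2$. The load is $2z-4w$, and rings with $z\geq1$ exist. By the balance lemma, some relation has $z\geq1$ and $z\geq2w$. We fix such a relation.

\paragraph{Case (ii): $A<\pi/2$ and $q=2$}
Now $\varphi=0$ and $A_{34}=\pi/2-A$. So $\sin A=\sqrt3\cos\psi\cot(\pi/r)$, and $\cos\psi=\sin A\sin\delta$ gives $\sin\delta=\tan(\pi/r)/\sqrt3$. Thus $r\geq4$.

If $r=4$, then $\cos2\delta=\frac13$, so $\delta/\pi$ is irrational. We find $\theta_{12}=2\delta$, $\theta_{13}=\pi/2+\delta$ and $\theta_{14}=\pi/2-\delta$. For the multiples of $\delta$ to cancel, each ring must have at least twice as many $14$-tiles as $12$-tiles. This contradicts the balance lemma.

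If $r\geq5$, then $\varphi'>54\dg$ and $\psi>76\dg$, so $z\leq2$ in the fixed relation. For $z=1$ we have $w=0$ and hence $y\geq2$, but $2\varphi'+\psi>\pi$. For $z=2$ we need $y=0$ and $w=1$, so $\tan\psi=\cot(\delta/2)$. But $\tan\psi=2\cot\delta=\cot(\delta/2)-\tan(\delta/2)$.

\paragraph{Case (iii): $A<\pi/2$ and $q\geq3$}
Equations \eqref{eq:paw} and~\eqref{eq:twopsi} give $\cos(A/2)\leq\frac2{\sqrt3}\cos A$. Therefore
\[
30\dg<A<35\dg,\qquad\psi\geq90\dg-A/2>72\dg,\qquad\varphi,\varphi'\geq A .
\]
These bounds exclude $z\geq2$ in~\eqref{eq:chains}. So the fixed ring is a single chain, and it has two or three inner walls. Suppose it has three. If $r\geq4$, then $\varphi'>45\dg$, and the left-hand side of~\eqref{eq:chains} exceeds $2A+45\dg+90\dg-A/2>180\dg$. If $q=r=3$, then $3A+\psi=\pi=A+2\psi$, so $A=36\dg$. Both are impossible, and we conclude $\varphi+\varphi'+\psi=\pi$.

Let $\Pi=\cos\varphi\cos\varphi'\cos\psi$. As the $\varphi_e$ are now the angles of a triangle, we have $\sum\sin^2\varphi_e=2+2\Pi$ and $\sum\tan\varphi_e\tan\varphi_f=1+1/\Pi$, where the latter sum runs over the three pairs. By~\eqref{eq:hub}, $\cot A_e=h\tan\varphi_e$. The identity $\sum\cot A_e\cot A_f=1$ thus gives $h^2=\Pi/(1+\Pi)$ and $R^2=1/(1+\Pi)$. Hence $\sum\cos^2\theta_e=R^2\sum\sin^2\varphi_e=2$.

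Put $c=\cos(\pi/q)$, $c'=\cos(\pi/r)$ and $s=\sin^2\delta$. The triangle with angles $\varphi,\varphi',\psi$ has sides proportional to $c,c',\cos\delta$, so the law of cosines gives $\cos\psi=s/(cc')$. On the other hand, $\tan\psi=2\cot\delta$ gives $\cos^2\psi=s/(4-3s)$. We arrive at
\[
c^2+c'^2=1+s,\qquad c^2c'^2=s(4-3s).
\]
From $4c^2c'^2\leq(c^2+c'^2)^2$ we get $0<s\leq\frac1{13}$. For $q\geq4$, the sum $c^2+c'^2$ is $1$ or exceeds $1.15$. So $q=3$, and the equations give $s=\frac18(5-\sqrt{21})$ and $c'^2\approx0.802$. This lies strictly between $\cos^2(\pi/6)=0.75$ and $\cos^2(\pi/7)\approx0.812$. With this contradiction, Theorem~\ref{thm:equilateral} is proved.

\section{All tiles with a half-turn symmetry are Hill tetrahedra}\label{sec:halfturn}

We begin with formulas that will also be needed in Section~\ref{sec:asymmetric}. Suppose $\ell_{12}=\ell_{23}=\ell_{34}=1$, and put
\[
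\alpha=\theta_{12},\quad\beta=\theta_{23},\quad\gamma=\theta_{34},\quad P=\tan(\tfrac12\angle123),\quad Q=\tan(\tfrac12\angle234).
\]
In the spherical triangle at vertex $2$, the sides $\angle123$ and $\angle324=\frac12(\pi-\angle234)$ enclose the angle $\beta$. The cotangent formula of spherical trigonometry gives
\begin{equation}\label{eq:path}
\frac{\sin(\alpha+\beta)}{\sin\alpha}=\frac{2P(Q+P\cos\beta)}{1+P^2},\qquad
\sin\beta\cot\theta_{24}=\frac{1-P^2-2PQ\cos\beta}{2P\sqrt{1+Q^2}}.
\end{equation}
At vertex $3$ the same holds with $(\gamma,\theta_{13},Q,P)$ in place of $(\alpha,\theta_{24},P,Q)$.

\begin{lemma}\label{lem:hill}
If $P=Q$, then $\theta=\theta_{13}=\theta_{24}$ satisfies
\begin{equation}\label{eq:helix}
\cos\theta\cos(\beta/2)=-\cos(\alpha+\beta/2).
\end{equation}
If, in addition, $\theta=\pi/2$, then $T$ is a Hill tetrahedron.
\end{lemma}
\begin{proof}
Let $k=\cos\angle123$. The first equation in~\eqref{eq:path} becomes
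\begin{equation}\label{eq:k}
\sin(\alpha+\beta)=(1-k)(1+\cos\beta)\sin\alpha .
\end{equation}
By~\eqref{eq:cos}, $\cos\theta=-\cos(\alpha+\beta)-(1-k)\sin\alpha\sin\beta=-\cos(\alpha+\beta)-\sin(\alpha+\beta)\tan(\beta/2)$, which is~\eqref{eq:helix}. The three edge vectors along the path $1234$ have inner products $-k$, $-k$ and $k^2-(1-k^2)\cos\beta$. If $\theta=\pi/2$, the second equation in~\eqref{eq:path} gives $\cos\beta=k/(1-k)$, and the third inner product is $-k$ too.
\end{proof}

\begin{theorem}\label{thm:halfturn}
If $T$ has a tiling and a half-turn symmetry, then $T$ is a Hill tetrahedron.
\end{theorem}
\begin{proof}
Let the half-turn be $(14)(23)$, so that $\ell_{12}=\ell_{34}$ and $\ell_{13}=\ell_{24}$. No face is equilateral, by Theorem~\ref{thm:equilateral}. There is no hub either, as a hub and its image would give five equal edges. If all joints are plain, we are done by Lemma~\ref{lem:plain}, because $S_2$ and $H'(\pi/4)$ have no half-turn symmetry.

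Otherwise $T$ has an isosceles face and, by Observation~\ref{obs:mirror}, no mirror plane. In particular no cycle of four edges has a single length. After relabelling and scaling, we have $\ell_{12}=\ell_{23}=\ell_{34}=1$, $\ell_{13}=\ell_{24}=b\neq1$ and $\ell_{14}=c\neq1$. We give $12$ and $34$ weight $1$, and $23$ weight $-2$.

\emph{Suppose $c\neq b$.} Around an edge of length $b$, isosceles and scalene faces alternate, so $\theta=\pi/q$. By Lemma~\ref{lem:hill} it suffices to rule out $q\geq3$. In that case $2\alpha+\beta>\pi$ by~\eqref{eq:helix}, and $\alpha+\beta>2\pi/3$ by~\eqref{eq:vertex}.

Walk around a unit edge. The tiles with angle $\alpha$ come in mirror pairs that share a scalene face. Each isosceles face has its apex at one end of the edge, and that end changes exactly when we cross a tile with angle $\beta$. So both numbers of tiles are even, and the relations read $x\alpha+y\beta=\pi$. At a leg of a twisted joint we have $x,y\geq1$, and thus $x=1$. This edge has negative load, so another relation has $x>2y$. That relation must have $y=0$, so $\alpha$ divides $\pi$.

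Now consider the relation $\alpha+y\beta=\pi$. If $y=1$, then~\eqref{eq:helix} gives $\cos\theta=1$. If $y\geq2$, then $\alpha+\beta>2\pi/3$ forces $\alpha=\pi/2$ and $\beta=\pi/4$, and~\eqref{eq:helix} gives $\cos\theta=\tan(\pi/8)<\frac12$. Both are impossible.

\emph{Suppose $c=b$.} This type was settled by Edmonds~\cite{edmonds}; the balance lemma gives a short argument. The half-turn reverses two paths of equal edges, $1234$ and $3142$. By symmetry we may assume $b<1$, so that $\alpha>\beta$ by Observation~\ref{obs:legs}. If $\alpha=\pi/2$, we are done by applying Lemma~\ref{lem:hill} to the path $3142$.

With $k=\cos\angle123>0$, the condition $\ell_{14}=\ell_{13}$ reads $\cos\beta=(1-2k+2k^2)/(2-2k^2)$. Together with~\eqref{eq:k}, this yields
\[
k\sin\beta\cot\alpha=\frac{k(2-3k)}{2-2k^2}=\frac12-\cos\beta .
\]
So if $\alpha<\pi/2$, then $\pi/3<\beta<\alpha<\pi/2$. Each unit edge then has five tiles, always with the same number of angles $\alpha$. By the balance lemma that number is twice the number of angles $\beta$, which is impossible.

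If $\alpha>\pi/2$, note that the two faces at the edge $12$ are not congruent, while those at $23$ are. So a ring has an even number of angles $\alpha$, hence at most two. Some unit edge has non-negative load, and its relation must be $2\alpha+\beta=2\pi$. Then~\eqref{eq:helix} gives $\cos\theta>1$, a contradiction.
\end{proof}

\section{Tiles without symmetry}\label{sec:asymmetric}

In this section we prove the following, and then deduce Theorem~\ref{main1}.

\begin{theorem}\label{thm:asymmetric}
If $T$ has a tiling and no non-trivial symmetry, then $T$ is some $H'(\alpha)$ or $H''(\pi/4)$.
\end{theorem}

The shapes in Theorem~\ref{thm:hub} and Lemma~\ref{lem:plain} are all symmetric. Together with Theorem~\ref{thm:equilateral}, this shows that $T$ has no equilateral face and no hub, and that our recurrent tiling has a twisted joint. Each tile is labelled in a unique way, and by Lemma~\ref{lem:joints} a face only meets faces with the same label.

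Call two edges of $T$ \emph{linked} if they are the legs of a face that occurs in a twisted joint. Links divide the edges into \emph{classes}, and the tile edges that coincide along an edge of the tiling belong to one class. A class is a connected set of edges of equal length. It contains no triangle, no three edges at a vertex, and no four-cycle (which would give a mirror plane). So it is a path of one, two or three edges. We call it a \emph{single}, a \emph{pair} or a \emph{triple}.

\begin{lemma}\label{lem:parity}
Each relation has the form $\sum m_e\theta_e=\pi$, where $e$ runs over one class, the $m_e$ are non-negative integers, and $2m_e$ is the number of tiles that contribute the edge $e$. If both end edges of a triple occur in a relation, so does the middle edge. Any two linked edges occur together in some relation.
\end{lemma}
\begin{proof}
Regard the faces of $T$ as nodes, and each edge of the class as an arc between its two faces. The arcs form a path; for the triple $\{12,23,34\}$ its nodes are $124$, $123$, $234$, $134$. A ring defines a closed walk on this path. Such a walk uses a connected set of arcs, each an even number of times. For the last statement, take a leg of a twisted joint.
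\end{proof}

In particular, the dihedral angle of a single is of the form $\pi/p$.

\subsection{Pairs}

The two angles of a pair differ, by Observation~\ref{obs:legs}. We denote them by $\theta>\theta'$, and write $(x,y)$ for the relation $x\theta+y\theta'=\pi$.

\begin{lemma}\label{lem:supplementary}
If some pair has $\theta+\theta'=\pi$, then $T$ is some $H'(\alpha)$ or $H''(\pi/4)$.
\end{lemma}
\begin{proof}
Let the pair be $\{12,13\}$. Since $\theta$ is obtuse, its relations are $(1,1)$ or of the form $(0,y)$. The balance lemma excludes the latter. So each ring of the pair has four tiles, with faces $124$, $123$, $134$, $123$ in cyclic order, and every joint at $123$ is twisted.

The two tiles of such a joint make straight angles at $12$ and $13$. They form a tetrahedron $U$ with vertices $2,3,4,4'$, where $1$ is the midpoint of the edge $f=44'$. This tetrahedron has a half-turn symmetry whose axis crosses $f$. The four tiles around $12$ or $13$ form two copies of $U$ with a whole face in common, so the copies of $U$ tile face-to-face. By Theorem~\ref{thm:halfturn}, $U=H(\alpha)$ for some $\alpha$. Since $f$ is the only edge of $U$ with a vertex of the original tiling in its interior, copies of $f$ meet only copies of $f$.

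If $\alpha=\pi/3$, then $T$ is $H'(\pi/3)$ or $S_2$, according to whether $f$ is short or long; the latter is symmetric. If $\alpha\neq\pi/3$, then $U$ has only one half-turn symmetry, so $T$ is $H'(\alpha)$ or $H''(\alpha)$. In the case of $H''(\alpha)$, the edge $f$ has dihedral angle $\pi-2\alpha$. The only other edges of $U$ of the same length are the two with angle $\alpha$, and these can now meet only each other. So $T$ has an edge with angle $\pi-2\alpha$ and an edge with angle $\alpha$, each of which meets only its own copies. By Lemma~\ref{lem:parity} both angles divide $\pi$, which leaves $\alpha=\pi/4$.
\end{proof}

From now on we assume that no pair has $\theta+\theta'=\pi$, and work towards a contradiction.

\begin{lemma}\label{lem:pair}
Each pair has $\theta\leq\pi/2$ and $\theta'\leq\pi/4$.
\end{lemma}
\begin{proof}
By the balance lemma some relation has $x\geq y$. It is not $(1,1)$, so $x\geq2$ and $\theta\leq\pi/2$. Suppose $\theta'>\pi/4$. Then each relation is $(2,0)$ or has $x+y=3$, and only one relation can have $x+y=3$, because $\theta\neq\theta'$. Some relation has $x\leq y$, and some relation has $x,y\geq1$. So $(1,2)$ is a relation, and by the balance lemma so is $(2,0)$. But then $\theta'=\pi/4$.
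\end{proof}

\begin{lemma}\label{lem:triple}
There is a triple.
\end{lemma}
\begin{proof}
Suppose not. Then no dihedral angle is obtuse, and there is a pair, say $\{12,13\}$ with $\theta_{12}>\theta_{13}$. Let $s=\cos\angle123=\cos\angle132$. By~\eqref{eq:cos} at vertex $1$ we have $\angle213\leq\pi/2$. So $s\leq1/\sqrt2$, with equality only if $\theta_{12}=\theta_{14}=\pi/2$. At vertices $2$ and $3$ we get
\begin{align}
\cos\theta_{24}&=-\cos\theta_{12}\cos\theta_{23}+s\sin\theta_{12}\sin\theta_{23},\label{eq:24}\\
\cos\theta_{34}&=-\cos\theta_{13}\cos\theta_{23}+s\sin\theta_{13}\sin\theta_{23}.\label{eq:34}
\end{align}
The conditions $s=1/\sqrt2$, $\theta_{23}=\pi/2$ and $\theta_{13}=\pi/4$ do not all hold, since they describe the symmetric tetrahedron $H(\pi/4)$. As $\theta_{13}\leq\pi/4$, Equation~\eqref{eq:34} therefore gives $\theta_{34}>\pi/3$. It also gives $\cot\theta_{23}\leq s\tan\theta_{13}\leq1/\sqrt2$, so $\theta_{23}>\pi/4$. By~\eqref{eq:vertex}, both $\theta_{12}$ and $\theta_{14}$ exceed $\pi/4$. Finally, \eqref{eq:24} gives $\theta_{24}\geq\pi/4$, with equality only if $s=1/\sqrt2$ and $\theta_{23}=\pi/2$.

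If there were a second pair, its smaller angle would have to be $\theta_{24}=\pi/4$. Exchanging the roles of the pairs shows $\theta_{13}=\pi/4$, and all three conditions above would hold. So the four other edges are singles.

Now $\theta_{34}=\pi/2$. Hence $0<\cot\theta_{23}=s\tan\theta_{13}\leq1/\sqrt2$, which forces $\theta_{23}=\pi/3$. Then $\tan\theta_{13}\geq\sqrt{2/3}$, so $\theta_{13}>\pi/5$. Equation~\eqref{eq:24} shows that $\cos\theta_{24}\leq\sqrt{3/8}$ and that
\[
\cos\theta_{24}=\frac{\sin(\theta_{12}-\theta_{13})}{2\sin\theta_{13}}>0 .
\]
So $\theta_{24}=\pi/3$ and $\theta_{12}=2\theta_{13}$. By any relation of the pair, $\theta_{13}$ divides $\pi$, so $\theta_{13}=\pi/4$ and $s=1/\sqrt3$. But then~\eqref{eq:cos} gives $\cos\theta_{14}=1/(3\sqrt2)$, which is impossible for a single.
\end{proof}

\subsection{Triples}

Let $\{12,23,34\}$ be a triple, and use the notation of~\eqref{eq:path}. We have $P\neq Q$, as otherwise $T$ would have a half-turn symmetry; say $P<Q$. In particular $\ell_{13}\neq\ell_{24}$, so the other three edges do not form a triple. By Lemma~\ref{lem:pair}, their dihedral angles are at most $\pi/2$. Writing $c=\cos\beta$, we get from $\theta_{13}\leq\pi/2$ and~\eqref{eq:path} that
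\begin{equation}\label{eq:nonobtuse}
P^2+2PQc<Q^2+2PQc\leq1 .
\end{equation}

\begin{lemma}\label{lem:crowded}
\begin{compactitem}
\item[(i)] $2\gamma+\beta>\pi$.
\item[(ii)] If $\beta\leq\pi/2$, then $2\alpha+\beta>\pi$.
\item[(iii)] $\alpha+\beta+\gamma\neq\pi$.
\end{compactitem}
\end{lemma}
\begin{proof}
The inequality in (i) is equivalent to $\sin(\gamma+\beta)<\sin\gamma$, and similarly for (ii). By~\eqref{eq:path}, both follow from these consequences of~\eqref{eq:nonobtuse}:
\begin{align*}
1+Q^2-2Q(P+Qc)&\geq2Q(Q-P)(1-c),\\
1+P^2-2P(Q+Pc)&\geq(Q-P)(Q-P+2Pc).
\end{align*}
If $\alpha+\beta+\gamma=\pi$, then $\sin(\alpha+\beta)/\sin\alpha$ and $\sin(\gamma+\beta)/\sin\gamma$ are positive and have product one. By~\eqref{eq:path}, $(2Q^2+2PQc)(2P^2+2PQc)=(1+Q^2)(1+P^2)$, with positive factors. This contradicts~\eqref{eq:nonobtuse}.
\end{proof}

Write the relations of the triple as $x\alpha+y\beta+z\gamma=\pi$. By Lemma~\ref{lem:parity}, there is a relation $\mathcal{R}_\alpha$ with $x,y\geq1$ and a relation $\mathcal{R}_\gamma$ with $y,z\geq1$. Moreover, $y=0$ implies $xz=0$.

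\paragraph{Case (i): $\beta\leq\pi/2$}
By parts (i) and (ii) of Lemma~\ref{lem:crowded}, each relation with $y\geq1$ has $x+z\leq1$. So $\mathcal{R}_\gamma$ has $x<y$. The balance lemma gives a relation with $x>y$, which must have $y=z=0$. Thus $\alpha$ divides $\pi$, and $2\alpha+\beta>\pi$ leaves $\alpha\in\{\pi/3,\pi/2\}$. If $\alpha=\pi/3$, then $\pi/3<\beta\leq\pi/2$, and $\mathcal{R}_\alpha$ cannot hold. So $\alpha=\pi/2$, and in the same way $\gamma=\pi/2$. Now~\eqref{eq:path} gives $(1-P^2)c=2PQ=(1-Q^2)c$, contradicting $P\neq Q$.

\paragraph{Case (ii): $\beta>\pi/2$}
Each relation has $y\leq1$, and those with $y=1$ have $z\leq1$ by Lemma~\ref{lem:crowded}(i). Suppose $\beta+\gamma\neq\pi$. Then all relations have $x\geq y$, and $\mathcal{R}_\gamma$ has $x\geq2$ by Lemma~\ref{lem:crowded}(iii). This contradicts the balance lemma. So $\beta+\gamma=\pi$, and $P+Qc=0$ by~\eqref{eq:path}.

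The relation $\mathcal{R}_\alpha$ now has $z=0$ and says that $\gamma=x\alpha$. Here $x\geq2$, since $\alpha+\beta=\pi$ would require $Q+Pc=0$. As $\mathcal{R}_\alpha$ has $z<y$, some relation has $z>y$, and that relation shows that $\gamma$ divides $\pi$. So $\gamma\leq\pi/3$ and $\alpha\leq\pi/6$. By~\eqref{eq:vertex}, both $\theta_{13}$ and $\theta_{14}$ exceed $\pi/3$. By Lemma~\ref{lem:pair} these two edges are not a pair, so $13$ is a single and $\theta_{13}=\pi/2$.

With $\cos\gamma=-c=P/Q$, this means $Q^2=1+2P^2$. The first equation in~\eqref{eq:path} becomes $\sin(\gamma-\alpha)=2\cos\gamma\sin\alpha$, that is, $\tan\gamma=3\tan\alpha$. Since $\tan(x\alpha)>x\tan\alpha$, we must have $x=2$. Hence $\alpha=\pi/6$, $\gamma=\pi/3$, $P^2=\frac12$ and $Q^2=2$. From \eqref{eq:cos} and~\eqref{eq:path} we compute $\cos\theta_{14}=1/(2\sqrt3)$ and $\cot\theta_{24}=1/\sqrt2$. Both angles exceed $\pi/4$, so $14$ and $24$ are not a pair. Yet $14$ is not a single either, because $\theta_{14}$ does not divide $\pi$. This contradiction proves Theorem~\ref{thm:asymmetric}.

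\begin{proof}[Proof of Theorem~\ref{main1}]
The listed shapes tile by Section~\ref{sec:constructions}. Conversely, let $T$ have a tiling. By Theorem~\ref{thm:equilateral} it has no equilateral face, and hence no symmetry of order three. If it has a hub, a half-turn symmetry, or no symmetry at all, then it is on the list by Theorem \ref{thm:hub}, \ref{thm:halfturn} or~\ref{thm:asymmetric}, respectively. The square of a symmetry of order four is a half-turn, so in the only remaining case $T$ has a mirror plane and no hub. Then it is on the list by Observation~\ref{obs:mirror} and Lemma~\ref{lem:plain}.
\end{proof}

\section{Topics for further research}\label{sec:further}

Our proof depends on the face-to-face condition from Lemma~\ref{lem:joints} onwards. Without it, the problem remains open.

\begin{problem}
Is there a tetrahedron, other than $S_2$, $S_4$ and the members of Goldberg's three families, that tiles space in some way? Is there an acute one?
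\end{problem}
\begin{facts}
By Theorem~\ref{main1}, no tiling by such a tetrahedron could be face-to-face. Tiles of that kind do exist: every $H''(\alpha)$ tiles space~\cite{goldberg}, but in general not face-to-face. Any tile has Dehn invariant zero~\cite{debrunner}, and a count of dihedral angles is still available if edges are weighted by length~\cite{chentouf}.
\end{facts}

\begin{problem}
Which simplices tile $\mathbb{R}^d$ face-to-face for $d\geq4$? Does each of them have a tile-transitive tiling?
\end{problem}
\begin{facts}
Kopczy\'nski et al.~\cite{kopczynski} prove that $\mathbb{R}^d$ has no acute triangulation for $d\geq5$, and that $\mathbb{R}^4$ has none whose dihedral angles are bounded away from $\pi/2$. Together with Theorem~\ref{main3}, this shows that no acute simplex tiles face-to-face in any dimension $d\geq3$.
\end{facts}

\end{document}
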